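\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Fun}{Fun}
\newcommand{\D}{\mathcal D}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
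\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\s}{\mathfrak s}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\g}{\hat{\mathfrak g}}\newcommand{\sfp}{\mathsf p}\newcommand{\sfq}{\mathsf q}
\newcommand{\sfF}{\mathsf F}\newcommand{\sfL}{\mathsf L}\newcommand{\bT}{\mathbb T}
\newcommand{\at}{\mathrm{at}}\newcommand{\wt}{\mathrm{wt}}\newcommand{\spec}{\mathrm{spec}}
\newcommand{\iHom}{\underline{\Hom}}\newcommand{\Dbz}{\mathbf D_{\mathrm{BZ}}}

\begin{document}
\title{The categorical local Langlands conjecture reduces to its cuspidal case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any quasisplit group over a $p$-adic field. We prove that the categorical local Langlands conjecture of Fargues--Scholze for $G$ follows from its restriction to cuspidal sheaves on $G$ and its Levi subgroups. This comes from an unconditional structure theorem. Every generic Bernstein component whose cuspidal support has irreducible parameter gives rise to a direct factor of $\D(\Bun_G)$, and this factor is the category of ind-coherent modules over a separable algebra on a connected component of $\Par_G$. No local Langlands correspondence and no condition on $p$ is assumed. In particular:
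\begin{itemize}
\item For every $G$ and every principal series component $C$ of $\Par_G$, the category $\IndCoh(C)$ is a direct factor of $\D(\Bun_G)$.
\item The Eisenstein compatibility conjectured by Hansen--Mann holds for every $G$, and the full conjecture holds for $\mathrm{GL}_n$, $\mathrm{GSp}_4$, $\mathrm{SO}_{2n+1}$ and $\mathrm U_n$.
\end{itemize}
The main new tool is an Atiyah class for sheaves on $\Bun_G$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $F/\mathbf Q_p$ be a finite extension, $G/F$ a quasisplit connected reductive group, and $(B,\psi)$ a Whittaker datum. Coefficients are $\Lambda=\overline{\mathbf Q}_\ell$ with $\ell\neq p$. Fargues--Scholze \cite{FS} construct an action $*$ of $\QCoh(\Par_G)$ on $\D(\Bun_G)$. Write $\iHom(A,-)$ for the right adjoint of $\cF\mapsto\cF*A$, and put $c_\psi=\iHom(i_{1!}W_\psi,-)$, where $W_\psi$ is the compactly induced Whittaker representation. The categorical local Langlands conjecture (CLLC) asserts that $c_\psi$ restricts to an equivalence
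\[
\D(\Bun_G)^\omega\xrightarrow{\ \sim\ }\Coh^{\mathrm{qc}}(\Par_G).
\]

Hansen--Mann \cite{HM} give a strategy for proving this. It requires a conjectural compatibility of $c_\psi$ with Eisenstein series. It also requires a classical local Langlands correspondence for $G$, satisfying the endoscopic character identities and agreeing with that of \cite{FS}. Our main theorem needs neither input.

Call a Bernstein component $\s=[M,\sigma]$ of $G(F)$ \emph{good} if the summand $W_{\s}$ of $W_\psi$ is nonzero and the Fargues--Scholze parameter of $\sigma$ is irreducible as a parameter for $M$. Let $C_\s$ be the connected component of $\Par_G$ below $\s$, and set
\[
\cW_\s=i_{1!}W_\s,\qquad c_\s=\iHom(\cW_\s,-),\qquad \cA_\s=c_\s(\cW_\s).
\]
Thus $\cA_\s$ is an associative algebra in $\QCoh(C_\s)$. Take the Bernstein components of $M(F)$ above $\s$, apply all Hecke operators for $M$, and then apply the Eisenstein functors for all parabolics with Levi $M$. Let $\D_\s\subset\D(\Bun_G)$ be the subcategory generated by the resulting sheaves.

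\begin{thm}\label{main}
Let $G$ be any quasisplit group and $\s$ a good Bernstein component.
\begin{enumerate}[label=(\roman*)]
\item The algebra $\cA_\s$ is a nonzero vector bundle on $C_\s$, and its fibers are semisimple algebras.
\item The category $\D_\s$ is a direct factor of $\D(\Bun_G)$, stable under the spectral action, and $c_\s$ induces an equivalence
\[
\D_\s^\omega\xrightarrow{\ \sim\ }\Coh(C_\s,\cA_\s)
\]
with the category of right $\cA_\s$-modules in $\Coh(C_\s)$.
\end{enumerate}
\end{thm}

So $\D_\s$ is the category of twisted ind-coherent sheaves on a finite \'etale cover of $C_\s$, including its singular locus. We also show that $\cA_\s$ pulls back to the analogous algebra for $M$ (Theorem \ref{sep}).

Recall from \cite{HHS} the orthogonal decomposition of $\D(\Bun_G)$ into a cuspidal and an Eisenstein part. The stack $\Par_G$ is likewise the disjoint union of its irreducible and reducible loci. Consider the following special case of CLLC.
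\begin{itemize}[leftmargin=4em]
\item[(Cusp)] The functor $c_\psi$ induces an equivalence $\D(\Bun_G)^{\mathrm{cusp},\omega}\simeq\Coh^{\mathrm{qc}}(\Par_G^{\mathrm{irr}})$.
\end{itemize}
For semisimple $G$ both sides of (Cusp) are semisimple categories.

\begin{thm}\label{reduction}
Let $G$ be any quasisplit group whose proper standard Levi subgroups satisfy \textup{(Cusp)}. Then $c_\psi$ induces an equivalence
\[
\D(\Bun_G)^{\mathrm{Eis},\omega}\xrightarrow{\ \sim\ }\Coh^{\mathrm{qc}}(\Par_G^{\mathrm{red}}).
\]
Consequently CLLC for $G$ is equivalent to \textup{(Cusp)} for $G$.
\end{thm}

On the way we prove the working hypothesis of \cite{HM}, which is Conjecture 1.6.2 there.

\begin{thm}\label{eisintro}
For every quasisplit $G$ and every standard parabolic $P$ with Levi $M$, there is an isomorphism $c_\psi\circ\Eis_{P^-!}\simeq\Eis_P^{\spec}\circ c_{\psi_M}$ of functors on $\D(\Bun_M)^\omega$.
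\end{thm}

The following consequences are unconditional. Let $T\subset B$ be a maximal torus.

\begin{cor}\label{applications}
\begin{enumerate}[label=(\roman*)]
\item Let $G$ be any quasisplit group and $C$ a connected component of $\Par_G$ meeting the image of $\Par_T$. Then $c_\psi$ identifies a direct factor of $\D(\Bun_G)^\omega$ with $\Coh(C)$.
\item Let $G$ be any quasisplit semisimple group. Consider pairs $(\phi,\rho)$, where $\phi$ is a discrete $L$-parameter whose semisimplification factors through ${}^LT$, and $\rho$ is an irreducible representation of $S_\phi$ which is cuspidal in the sense of \cite{BMK}. Their conjugacy classes inject canonically into the set of pairs $(b,\pi)$, where $b$ is basic and $\pi$ is an irreducible supercuspidal representation of $G_b(F)$. The Fargues--Scholze parameter of $\pi$ is $\phi^{\mathrm{ss}}$.
\item The Eisenstein part of CLLC holds for $\mathrm G_2$.
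\item CLLC holds for every very well-understood group in the sense of \cite[\S8]{HM}. This includes $\mathrm{GL}_n$, $\mathrm{GSp}_4$, $\mathrm{SO}_{2n+1}$ and $\mathrm U_n$.
\end{enumerate}
\end{cor}

Parts (i) and (ii) allow, for example, $\mathrm E_8$ with $p\le5$ and wildly ramified parameters.

\subsection{Summary of the proof}

\subsubsection*{Step 1: The Atiyah class}
A Chern class on the local Hecke stack gives a natural map $\at_A\colon A\to\sfL*A$ for $A\in\D(\Bun_G)$. For semisimple $G$, the complex $\sfL$ is the shifted cotangent complex of $\Par_G$. The map satisfies a Leibniz rule with respect to Hecke operators, and it vanishes on the Whittaker sheaf.

\subsubsection*{Step 2: Weights}
We contract $\at$ with a central cocharacter of $\hat M$. By the Leibniz rule the resulting operator measures the central weight, and by the vanishing it kills Whittaker coefficients. So certain Whittaker coefficients can only occur in weight zero. A graded Nakayama lemma then gives Theorem \ref{eisintro}. The same weight argument shows that $\cA_\s$ is a vector bundle.

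\subsubsection*{Step 3: Separability}
The determinant of the map comparing $\cA_\s$ with its analogue for $M$ divides a Laurent polynomial built from Harish-Chandra's $\mu$-function and a spectral Jacobian. Newton polytopes show that this polynomial is a unit.

\subsubsection*{Step 4: Conclusion}
As a functor to $\cA_\s$-modules, $c_\s$ has a fully faithful right adjoint $r$. For a suitable sheaf $B$ on one unstable stratum, a spectral computation locates the support of the cone of $B\to rc_\s B$. The semiorthogonal decomposition of $\D(\Bun_G)$ then forces this cone to vanish. Hecke translates of such $B$ generate $\D_\s$.

\subsection{Influences and related work}

The framework is that of \cite{HM}, and we use their spectral geometric lemma in Step 4. We do not use their induction principle. Helm--Solleveld--Xu \cite{HSX} and Bertoloni Meli--Koshikawa \cite{BMK} supplied the further inputs that \cite{HM} needs for classical groups, so CLLC for many of these groups was known conditionally on Theorem \ref{eisintro}. A proof of that theorem has been announced by Hamann--Hansen--Mann, and for $\mathrm{GL}_2$ by Hamann--Imai; see \cite[\S1.1]{HM}.

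For general groups, the closest result is Zhu's tame equivalence for unramified groups \cite{Zhu}, transported to $\Bun_G$ in \cite{GHILZ}. It is constructed independently of the spectral action. Castro \cite{Cas} studies generic parameters, assuming among other things that $c_\psi$ is fully faithful there. Theorem \ref{reduction} is the local counterpart of the main result of \cite{GLC3}, whose proof rests on Kac--Moody localization.

Several ideas below are borrowed. The class $\xi$ of \S3 is a version of the degree two generator in derived Satake \cite{BF}. That the integrated spherical category behaves like differential operators on the stack of local systems is an idea of Beraldo \cite{Ber}. Commutators supported on the diagonal occur in relative Langlands duality \cite{BZSV,Liu}. The computation in \S\ref{ss:whit} adapts the quasi-minuscule case of Ng\^o--Polo \cite{NP}. The construction in \S\ref{ss:enh} is the Drinfeld--Pl\"ucker formalism \cite{AB}, and the functor $E_{\iota_*\cO}$ plays the role of the compactified Eisenstein series \cite{BG}. The factorization of $\mu$ in \S\ref{ss:sep} is a form of Shahidi's factorization by local coefficients \cite{Sha}.

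\subsection{What remains}

We do not prove (Cusp) for general $G$, and so we do not prove CLLC in general. The missing statement contains the classical correspondence for irreducible parameters. It also contains the assertion that cuspidal sheaves have irreducible parameters. For tame $G$ with $p$ prime to the order of the Weyl group, Cotner--Feng \cite{CF} show that non-singular supercuspidals have irreducible parameters. In that case Theorem \ref{main} applies to every generic Bernstein component with non-singular cuspidal support.

\subsection{Notation and conventions}

We use the six-functor formalism and the Hecke action of \cite[\S4, Appendix B]{HM}. Satake sheaves $\cS_V$ have $\ell$-complete integral forms, so maps between them are computed by \'etale cohomology. The twist $(1)$ on $\Div^1$ is by the cyclotomic character.

Fix an open subgroup of wild inertia which is normal in $W_F$ and acts trivially on $\hat G$. Let $W$ be a discretization of the quotient, acting on $\hat G$ through a finite group $\Gamma$. For $K$ a parabolic or Levi subgroup put ${}^LK=\hat K\rtimes\Gamma$ and
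\[
X_K=\Map_{B\Gamma}(BW,B{}^LK).
\]
This is a quasicompact open and closed substack of $\Par_K$. Let $\D_M$ be the direct factor of $\D(\Bun_M)$ over $X_M$, and write $X=X_G$. It suffices to prove our theorems on these factors.

A representation $V$ of ${}^LK$ defines a $W$-equivariant vector bundle on $X_K$, with homotopy coinvariants $V_W$. The categories $\QCoh(X_K)$ are rigid. For a parabolic $P$ with Levi $M$ we have maps
\[
\sfp\colon X_P\to X,\qquad \sfq\colon X_P\to X_M,\qquad \iota\colon X_M\to X_P,\qquad f=\sfp\iota,
\]
and $\Eis_P^{\spec}=\sfp_*\sfq^*$. These stacks are quasi-smooth with trivial dualizing complex, and $\sfp$ is proper \cite[\S\S3.3, 3.5]{HM}.

To absorb a sign, \emph{we write $\Eis_P$ for the functor $\Eis_{P^-!}$ of \cite{HHS}}. Similarly $I_P$ and $r_P$ denote normalized induction and Jacquet module along $P^-$. The \emph{weight} grading of $\D_M$ by characters of $Z(\hat M)^W$ is the decomposition by connected components. It is normalized so that the neutral component has weight zero and the spectral action is graded.

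We use the following facts. The first three are from \cite{HHS}, as recalled in \cite[\S\S4.7, 6.1]{HM}. For the last see \cite{BH} and \cite[Theorem 5.1.1]{HM}.
\begin{enumerate}[label=(F\arabic*)]
\item Eisenstein functors are transitive and preserve compact objects. We have $\Eis_Pi_{1!}=i_{1!}I_P$ and $\Dbz\Eis_P=\Eis_{P^-}\Dbz$.
\item Let $b\in B(M)$ be basic, of weight $\chi$. Up to normalization, $\Eis_Pi_{b!}$ equals $i_{b\sharp}$ if $\chi$ is strictly $\hat P$-dominant, and $i_{b!}$ if $\chi$ is strictly $\hat P$-antidominant. Every non-basic stratum arises in both ways. Parabolic inductions on basic strata are Eisenstein series of central weight.
\item There is an orthogonal decomposition $\D_G=\D_G^{\mathrm{cusp}}\oplus\D_G^{\mathrm{Eis}}$, where $\D_G^{\mathrm{Eis}}$ is generated by Eisenstein series from proper parabolics.
\item If $W_\s\ne0$, it is finitely generated and projective, and its endomorphism ring is the center of the block. Moreover $r_PW_\psi\simeq W_{\psi_M}$ for standard $P$, and $\Dbz$ exchanges the sheaves $\cW$ attached to $(\psi,\s)$ and $(\psi^{-1},\s^\vee)$.
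\end{enumerate}

\section{Spectral preparations}

Fix a parabolic $P$ with Levi $M$. Let $\hat{\mathfrak u}$ be the nilradical of $\Lie\hat P$, and let $h$ be the sum of the coroots in $\hat{\mathfrak u}$. This is a cocharacter of the torus $\bT=Z(\hat M)^{W,\circ}$. We also regard it as an element of $\g:=\Lie\hat G_{\mathrm{der}}$.

\subsection{Two lemmas on generation}

\begin{lem}\label{nakayama}
The functor $\sfq_*$ is conservative. If $\sfq_*\cN$ has $h$-weights $\le k$, then so does $\iota^*\cN$, and $\sfq_*\cN\to\iota^*\cN$ is an isomorphism in $h$-weight $k$. If $\cN$ is perfect, such a $k$ exists.
\end{lem}
\begin{proof}
The stack $X_P$ is a derived affine scheme modulo $\hat P$, so representations of $\hat M$ give compact generators of $\QCoh(X_P)$. Hence $\sfq_*$ identifies this category with modules over $\sfq_*\cO$. By the contraction principle \cite[\S\S2.13, 3.6]{HM}, the algebra $\sfq_*\cO$ is the sum of $\cO$ and terms of negative $h$-weight. Now compute $\iota^*$ by the bar resolution.
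\end{proof}

\begin{lem}\label{generation}
Let $K$ be $P$ or $G$, with $\mathfrak k=\Lie\hat K$ and $g\colon X_M\to X_K$. Let $N$ be a representation of ${}^LK$ containing $\mathfrak k^*$. Extend evaluation at $h$ to an ${}^LM$-invariant functional on $N$, and let $N_W\to g_*\cO$ be the induced map. Then for every $\cN\in\QCoh(X_K)$, multiplication gives a surjection
\[
\bigoplus_{n\ge0}H^*(X_K,(N_W)^{\otimes n}\otimes\cN)\longrightarrow H^*(X_K,g_*\cO\otimes\cN).
\]
The same holds with $h$ replaced by any element of $\Lie\bT$ with centralizer $\hat M$.
\end{lem}
\begin{proof}
We may assume $N=\mathfrak k^*$. For an affine ${}^LK$-scheme $Z$, put $Z^W=\Map_{B\Gamma}(BW,Z/{}^LK)$, which is affine over $X_K$. Then $\mathfrak k^W=\Spec\Sym(N_W)$ and $(\hat K/\hat M)^W=X_M$.

Let $\mathfrak m^\circ\subset\Lie\hat M$ be the locus of elements acting invertibly on $\mathfrak k/\Lie\hat M$, and put $Z=\hat K\times^{\hat M}\mathfrak m^\circ$. The point $h\in\mathfrak m^\circ$ makes $\hat K/\hat M$ an equivariant retract of $Z$. So $\cO_{Z^W}\to g_*\cO$ has a section.

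The map $Z\to\mathfrak k$ is the base change of the \'etale map $\mathfrak m^\circ/\!/\hat M\to\mathfrak k/\!/\hat K$. Taking homotopy $W$-fixed points of the latter gives an \'etale map $\Spec S'\to\Spec S$ of derived affine $\Lambda$-schemes. Therefore
\[
H^*(X_K,\cO_{Z^W}\otimes\cN)=H^*(X_K,\Sym(N_W)\otimes\cN)\otimes_{\pi_0S}\pi_0S'.
\]
Elements of $\pi_0S'$ restrict to constants on $X_M$, and the lemma follows.
\end{proof}

\subsection{The spectral Jacobian}\label{ss:jac}

Let $C$ be a connected component of $X$ containing the image of an irreducible parameter $\phi$ for $M$. Restrict $X_M$ and $X_P$ to $C$. We recall their structure from \cite[\S3.2]{HM}. The stack $X_M$ is smooth and consists of irreducible parameters. Its image contains all closed points of $C$. Its components are permuted transitively by $N_G(M)/M$, and each is a gerbe over a quotient of $\bT$ by a finite group. Twisting $\phi$ by unramified cocycles gives a smooth map $\bT\to X_M$.

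Call a nonzero rational function on a torus \emph{balanced} if it is a ratio of two Laurent polynomials whose Newton polytopes are translates of each other. Newton polytopes add under multiplication. So balanced functions form a group, and \emph{a regular balanced function is a unit}.

\begin{lem}\label{jacobian}
Over a dense open subset of the coarse space of $C$, the map $\iota$ is an isomorphism. Over this subset $\sfp$ is a Galois cover with group $N_G(M)/M$, pulled back from the coarse spaces. Let $t_P$ be the resulting rational section of $\iota^*\omega_\sfp$.
\begin{enumerate}[label=(\roman*)]
\item The pullback of $t_P$ to $\bT$ is balanced, in any trivialization.
\item Let $\iota^-\colon X_M\to X_{P^-}$ be the map for the opposite parabolic. There is an isomorphism $\iota^*\omega_\sfp\simeq\omega_{\iota^-}$ carrying $t_P$ to the evident generic trivialization.
\end{enumerate}
\end{lem}
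\begin{proof}
The tangent complex of $\sfp$ is $C^*(W,\mathfrak n)$ with $\mathfrak n=\Lie\hat G/\Lie\hat P$. On $\bT$ the inertia group $I$ acts through a finite quotient. So this complex is built from $[\mathfrak n^I\xrightarrow{1-\Phi}\mathfrak n^I]$ and its Tate twist shifted by one, where $\Phi$ is Frobenius. The eigenvalues of $\Phi$ at $z\in\bT$ are $a_i\alpha_i(z)$, for nonzero constants $a_i$ and nontrivial characters $\alpha_i$.

Hence the complex is generically acyclic, and so is $C^*(W,\hat{\mathfrak u})$. On that locus $\iota$ is an isomorphism and the proper map $\sfp$ is \'etale. The centralizer of a parameter there has identity component $\bT$, so it normalizes ${}^LM$. It lies in $\hat M$ wherever $N_G(M)/M$ acts freely on the coarse space. This proves the first assertions.

For a map of quasi-smooth stacks, the relative dualizing sheaf is the determinant of the cotangent complex, compatibly with the trivializations on the \'etale locus. Let $q$ be the cardinality of the residue field. Up to a unit, $t_P^{\pm1}$ is then
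\[
\prod_i\frac{1-a_i\alpha_i(z)}{1-q^{\pm1}a_i\alpha_i(z)},
\]
which gives (i). For (ii), $X_M$ is open in $X_P\times_XX_{P^-}$, so the cotangent complex of $\iota^-$ is pulled back from that of $\sfp$.
\end{proof}

\subsection{Orthogonality}

We regard central weights of Levi subgroups as elements of $X^*(\hat T)_{\mathbf R}$ through the Newton map. Fix an inner product on this space which is invariant under the Weyl and Galois groups.

\begin{lem}\label{orth}
Let $\cF$ be a perfect complex of weight $\lambda$ on the irreducible locus of $X_M$. Let $Q$ be a parabolic with Levi $L$, and let $\cG\in\QCoh(X_L)$ have strictly $\hat Q$-dominant weight $\chi$.
\begin{enumerate}[label=(\roman*)]
\item If $|\chi|>|\lambda|$, then $\RHom(\Eis_Q^\spec\cG,\Eis_P^\spec\cF)=0$.
\item If $Q=P^-$ and $\chi=\lambda$, then restriction to the open substack $X_M\subset X_Q\times_XX_P$ identifies this complex with $\RHom(\cG,\cF\otimes\omega_\iota)$.
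\end{enumerate}
\end{lem}
\begin{proof}
We may assume $\cG$ is perfect. We must compute the weight $\chi$ part of $\mathrm{CT}_Q^\spec\Eis_P^\spec\cF$. We use \cite[Theorem 3.6.3 and the proof of Theorem 3.7.1]{HM}. The Bruhat stratification of $X_Q\times_XX_P$ gives this object a finite filtration. The piece indexed by $w$ vanishes unless $w(\hat M)\subset\hat L$. In that case its weights have the form $w\lambda-\beta$, where $\beta$ is a sum of roots in the nilradical of $\hat Q$.

If $\chi$ is such a weight, pairing with $\chi$ gives $|\chi|^2\le(\chi,w\lambda)$. This is impossible in (i). In (ii) it forces $w\lambda=\lambda$, so $w$ lies in the Weyl group of $M$. Only the open stratum $X_M$ remains, and it contributes $\iota^!\sfq^*\cF=\cF\otimes\omega_\iota$.
\end{proof}

\section{Automorphic results}

\subsection{The Atiyah class}

Put $\sfL=(\g^*)_W\in\QCoh(X)$. For a representation $V$ of ${}^LG$, the action of $\g$ gives a $W$-equivariant map
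\[
\at_V\colon V\to\g^*\otimes V\to\sfL\otimes V.
\]

\begin{thm}\label{atiyah}
There is a natural transformation $\at_A\colon A\to\sfL*A$ on $\D_G$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $V$ we have $\at_{V*A}=V*\at_A+\at_V*A$, as $W$-equivariant natural transformations in $A$.
\item We have $\at_{\cW_\s}=0$ for every Bernstein component $\s$.
\end{enumerate}
\end{thm}

The equality in (i) is up to homotopy, and we need no higher compatibility in $V$.

Each simple factor of $G_{\overline F}$ has a highest root $\theta$, and $\gamma=\theta^\vee$ is its short dominant coroot. Let $V_0$ be the sum of the representations $V_\gamma$ over all simple factors. It is a representation of ${}^LG$. The support of $\cS_{V_\gamma}$ consists of an open stratum and the unit stratum $i$.

On the open stratum, a modification $\mathcal E\dashrightarrow\mathcal E'$ along a divisor $D$ determines a parabolic reduction of $\mathcal E|_D$. This parabolic stabilizes a unique line $\mathcal M$ in the relevant simple factor of $\mathrm{ad}\,\mathcal E|_D$. At the point $t^\gamma$ this is the root line of $-\theta$.

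By parity vanishing, $i^*\cS_{V_\gamma}$ lies in degrees $\le-2$ and $i^!\cS_{V_\gamma}$ lies in degrees $\ge2$. So $\RHom(i^*\cS_{V_\gamma},i^!\cS_{V_\gamma})$ lies in degrees $\ge4$. Hence the classes $c_1(\mathcal M)$ extend uniquely to a map
\[
\kappa\colon\cS_{V_0}\to\cS_{V_0}[2](1)
\]
on the local Hecke stack over $\Div^1$.

\subsection{The Leibniz rule}

Consider two legs $x,y$, and the fusion product
\[
\cS=\cS_{V_0,x}*\cS_{V,y}=\cS_{V,y}*\cS_{V_0,x}.
\]
The two presentations give two maps $\cS\to\cS[2](1)_x$ induced by $\kappa$. In one the modification at $x$ is made first, and in the other it is made second. Away from the diagonal, factorization identifies the two maps. Their difference is therefore canonically a class with support on the diagonal. Since $\cS$ is universally locally acyclic over $(\Div^1)^2$, purity writes this class uniquely as
\[
[\mathrm{diag}]\cdot\Omega_V,\qquad\Omega_V\in\End(\cS|_{x=y})=\End_{{}^LG}(V_0\otimes V).
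\]

The operator $\Omega_V$ is natural in $V$. Now take three legs $x,y,y'$. Moving $\kappa$ past $\cS_{V,y}*\cS_{V',y'}$ amounts to moving it past each factor in turn, compatibly with the identifications on the locus $x\ne y,y'$. Restricting to $y=y'$ gives
\[
\Omega_{V\otimes V'}=\Omega_V\otimes1+1\otimes\Omega_{V'}.
\]
By Tannaka duality, $\Omega$ is an ${}^LG$-invariant element of $\End(V_0)\otimes\Lie\hat G$.

Suppose $V$ has a highest weight vector $v_\mu$. Pull back along $(x,y)\mapsto t_x^\gamma t_y^\mu$, after extending the field of definition of the legs. Then $\cS$ becomes the highest weight line. Making the modification at $y$ first twists $\mathcal M$ by $\cO(\langle\theta,\mu\rangle D_y)|_{D_x}$. The Chern class of $\cO(D_y)|_{D_x}$, taken with its trivialization off the diagonal, is the class of the diagonal. So $\Omega$ acts on $v_\gamma\otimes v_\mu$ by $\pm\langle\theta,\mu\rangle$.

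It follows that the image of $\Omega\colon\End(V_0)^*\to\Lie\hat G$ contains every $\theta$. Being $\hat G$-stable, it contains $\g$. Choose an ${}^LG$-equivariant section $\g\to\End(V_0)^*$. Using its transpose, define
\[
\xi\colon\mathbf 1\to\cS_{V_0^*}*\cS_{V_0}\xrightarrow{1*\kappa}\cS_{V_0^*}*\cS_{V_0}[2](1)\to\cS_{\g^*}[2](1),
\]
where the modification of type $V_0$ is made first. By construction,
\begin{equation}\label{localleibniz}
\xi_x*\cS_{V,y}-\cS_{V,y}*\xi_x=[\mathrm{diag}]\cdot(V\to\g^*\otimes V).
\end{equation}

Let $\xi$ act on $\D_G$, and push forward along $\Div^1$. By Tate duality, $R\Gamma(\Div^1,-)(1)[2]$ computes $W$-homology. We obtain $\at_A\colon A\to\sfL*A$. Pushing \eqref{localleibniz} forward in the variable $x$ turns $[\mathrm{diag}]$ into the canonical map $\g^*\to(\g^*)_W$. This proves Theorem \ref{atiyah}(i).

\subsection{The Whittaker sheaf}\label{ss:whit}

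For Theorem \ref{atiyah}(ii) it suffices to show that $\kappa$ acts by zero on $T_{V_0}(i_{1!}W_\psi)$. Let $U$ be the unipotent radical of $B$. Write $\psi=\psi_0\circ\chi$, with $\chi\colon U\to\mathbb G_a$ nondegenerate. Then $T_{V_0}(i_{1!}W_\psi)$ is the $!$-pushforward of $\cS_{V_0}\otimes\psi$ along
\[
U(F)\backslash\Gr_G\to\Bun_G\times\Div^1.
\]
Stratify $\Gr_{\le\gamma}$ by its intersections $Z^\nu$ with the semi-infinite orbits through $t^\nu$. Here $\nu$ is zero or a Weyl conjugate of $\gamma$.

On the open stratum $Z^\gamma=L^+U\cdot t^\gamma$, the line $\mathcal M$ projects isomorphically and $U(F)$-equivariantly to the lowest root space. So $\kappa$ vanishes on $U(F)\backslash Z^\gamma$. It remains to show that the other strata contribute zero. We may check this at a geometric point of $\Div^1$, where $G$ is split over $B^+_{\mathrm{dR}}$.

The fundamental exact sequence $0\to F\to B_e\to B_{\mathrm{dR}}/B^+_{\mathrm{dR}}\to0$ and the character $\psi_0$ define a multiplicative local system $\cL_\psi$ on $B_{\mathrm{dR}}/B^+_{\mathrm{dR}}$. Over $\mathbb A^1=t^{-1}B^+_{\mathrm{dR}}/B^+_{\mathrm{dR}}$, the $F$-cover is a perfectoid open disc, on whose compactly supported cohomology $F$ acts trivially. Hence
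\begin{equation}\label{exp}
R\Gamma_c(\mathbb A^1,\cL_\psi)=0.
\end{equation}

The map from $U(F)\backslash Z^\nu$ to $\Bun_G$ factors through the stack of $B$-bundles whose $T$-bundle is the modification $t^\nu$ of the trivial one. Each geometric fiber of the map to this stack is
\[
\{u\in LU/L^+U:\ t^{-\nu}u\in\Gr_{\le\gamma}\}.
\]
On it, our sheaf is the Satake sheaf tensored with $\chi^*\cL_\psi$. We show that its compactly supported cohomology vanishes for $\nu\ne\gamma$.

If $\nu$ is not dominant, choose a simple root $\alpha$ with $\langle\alpha,\nu\rangle<0$. The subgroup $t^{-1}B^+_{\mathrm{dR}}$ of the root group acts on the fiber. It preserves the Satake sheaf, and $\chi^*\cL_\psi$ is equivariant against a nontrivial character sheaf. The vanishing follows from \eqref{exp}.

If $\nu=0$, the fiber is $Z^0$. Put $d=\langle2\rho,\gamma\rangle$. By \cite[\S7]{NP}, $Z^0$ is the union of the base point and the sets
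\[
Z_\beta=L^+U\cdot\{x_\beta(at^{-1}):a\ne0\}\subset\Gr_\gamma,
\]
for the long positive roots $\beta$ of our simple factor. Moreover $\dim Z_\beta=d/2+1-\langle\rho,\beta^\vee\rangle$. (This is a statement about points with values in a discrete valuation ring, so it applies to $B^+_{\mathrm{dR}}$.) The function $\chi\colon Z^0\to\mathbb A^1$ is $L^+U$-invariant. It vanishes on $Z_\beta$ unless $\beta$ is simple. For simple $\beta$ it is a nonzero multiple of $a$, and its fibers are $L^+U$-orbits of dimension $d/2-1$.

Let $K=\chi_!(\cS_{V_\gamma}|_{Z^0})$. Then $K|_{\mathbb G_m}\simeq\Lambda^r[2]$, where $r$ is the number of long simple roots. The stalk $K_0$ lies in degrees $\le-2$, by the dimension formula and the bound on $i^*\cS_{V_\gamma}$. The complex $R\Gamma_c(\mathbb A^1,K)$ is the zero weight space of $V_\gamma$, so it lies in degree $0$. Consider the triangle
\[
R\Gamma_c(\mathbb G_m,K)\to R\Gamma_c(\mathbb A^1,K)\to K_0.
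\]
It shows that $K_0$ lies in degree $-2$, and that the boundary map $H^{-2}(K_0)\to H^{-1}_c(\mathbb G_m,K)=\Lambda^r$ is an isomorphism. This boundary map is the specialization map of $K$ at $0$. Thus $K$ is constant, and \eqref{exp} gives the vanishing. This proves Theorem \ref{atiyah}. \qed

\section{Compatibility with parabolic induction}

\subsection{Enhanced Eisenstein series}\label{ss:enh}

\begin{prop}\label{enhanced}
There is a colimit-preserving $\QCoh(X\times X_M)$-linear functor
\[
\QCoh(X_P)\to\Fun^L(\D_M,\D_G),\qquad\cF\mapsto E_\cF,
\]
with $E_\cO=\Eis_P$. In particular $\D_G^{\mathrm{Eis}}$ is stable under the spectral action.
\end{prop}
\begin{proof}
Put $H=G\times M$. Let $U^-$ be the unipotent radical of $P^-$, and let $\overline{G/U^-}$ be the affine closure of $G/U^-=H/P^-$.

\emph{Kernels.} Let $I$ be a finite set. Given an $H$-bundle $(\mathcal E_G,\mathcal E_M)$ and legs indexed by $I$, consider sections of the associated $\overline{G/U^-}$-bundle which are meromorphic along the legs. Such a section induces a meromorphic map
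\[
(\det\Lie U^-)_{\mathcal E_M}\longrightarrow\textstyle\bigwedge^{\dim U^-}\mathrm{ad}\,\mathcal E_G.
\]
Let $\mathcal Y^I\to\Bun_H\times\Div^I$ classify the sections for which this map is nonzero on every geometric fiber. After bounding the poles, $\mathcal Y^I$ is locally closed in a relative Banach--Colmez space. Let $d$ be the degree of the divisor of the displayed map. It can only increase under specialization.

A modification at the legs transports meromorphic sections, so the Hecke groupoid of $H$ acts on $\mathcal Y^I$. This action is compatible with the projection to $\Bun_H\times\Div^I$. It is also compatible with the closed immersions $\mathcal Y^I\times_{\Div^I}\Div^J\to\mathcal Y^J$ attached to maps $I\to J$. Apply the formalism of correspondences and bounded sheaves in \cite[Appendix B]{HM}. It makes the ind-completed category of bounded sheaves on $\mathcal Y^I$ a module over the Hecke category of $H$, functorially in $I$. The $!$-pushforward to $\Bun_H\times\Div^I$ is a map of modules.

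Let $\Delta$ be the extension by zero, from $\Bun_{P^-}\times\Div^I$ to $\mathcal Y^I$, of the invertible sheaf which normalizes $\Eis_P$. Its pushforward is the kernel of $\Eis_P$.

Let $N$ be a representation of $({}^LH)^I$. A parabolic reduction extends uniquely across a modification. So $N*\Delta$ is supported on finitely many of the strata
\[
j_d\colon(\Bun_{P^-}\times_{\Bun_M}\mathrm{Hck}_M^I)_d\longrightarrow\mathcal Y^I,
\]
which are locally closed after bounding the modification. By base change, restriction to these strata turns convolution with a sheaf on the Hecke stack of $G$ into convolution with its constant term. The normalized constant term is monoidal and corresponds to restriction to ${}^LM$ \cite[\S\S VI.7, VI.9, VI.11]{FS}. Hence, omitting the normalizing sheaf,
\begin{equation}\label{strata}
j_d^*(N*\Delta)=\cS_{N_{-d}},
\end{equation}
where $N_k$ is the part of $N|_{({}^LM)^I}$ of total $h$-weight $k$. This is compatible with tensor products and with change of $I$. The sign is fixed by (F2), since increasing $d$ moves towards Harder--Narasimhan reductions.

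\emph{A module structure.} Let $R=\cO(\hat H/\hat P)$, a commutative algebra in ind-representations of ${}^LH$. It is the sum of the representations $V\boxtimes(V_{\hat{\mathfrak u}})^*$ over irreducible $V$, so its $h$-weights are $\ge0$. Evaluation at the base point is an ${}^LP$-equivariant algebra map $R\to\Lambda$.

If $N$ has $h$-weights $\ge0$, the stratum $d=0$ is closed in the union of the strata supporting $N*\Delta$. Thus
\[
\RHom(N*\Delta,\Delta)=\RHom(\cS_{N_0},\mathbf 1),
\]
computed on that stratum. The restriction of $\cS_{N_0}$ to the unit section lies in degrees $\le0$. So this complex has no negative cohomology, and the mapping space is discrete.

This applies to all tensor powers of $R^{\boxtimes I}$. Evaluation therefore defines a map $R^{\boxtimes I}*\Delta\to\Delta$. By \eqref{strata} it is unital, associative, and compatible with change of $I$, up to homotopy. All the mapping spaces involved are discrete. So $\Delta$ is an $R^{\boxtimes I}$-module coherently in $I$, and the same holds for $\Eis_P$.

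\emph{Integration.} Let $\mathcal R$ be the colimit of $R^{\otimes I}\in\QCoh(X_H)$ over finite sets $I$ with a map to $BW$. This colimit is sifted, so it is also a colimit of associative algebras. The spectral action restricts to the Hecke action on each $I$, functorially \cite[\S X.1]{FS}. Hence $\Eis_P$ is an $\mathcal R$-module. We have
\[
\Spec\mathcal R=\Map_{B\Gamma}(BW,\Spec R/{}^LH),
\]
and $X_P$ is the open substack where the base point maps into $\hat H/\hat P$.

It remains to see that $\Eis_P$ is a module over this open substack. Let $\cL$ be a strictly $\hat P$-antidominant character of ${}^LM$, and let $V$ be the irreducible representation with lowest weight quotient $\cL$. The complement of $\hat H/\hat P$ is the zero locus of $N=V\boxtimes\cL^{-1}\subset R$. So we need the Koszul object $\Lambda\otimes_{\Sym N}\Delta$ to vanish, for a single leg. It has a finite filtration with graded pieces $\bigwedge^kN*\Delta[k]$. By \eqref{strata}, on the strata these form the Koszul complex of the surjection $N\to\Lambda$ of ${}^LM$-representations. That complex is split exact, which gives the vanishing.

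The last assertion follows because $\QCoh(X_P)$ is generated by pullbacks from $X_M$.
\end{proof}

\subsection{The weight operator}\label{ss:weight}

Let $\mathcal C$ be $\D_M$ or $\QCoh(X_M)$. Let $\wt$ be the endomorphism of $\mathrm{id}_{\mathcal C}$ which multiplies the part of $h$-weight $k$ by $k$. Evaluation at $h$ gives a map $f^*\sfL\to\cO_{X_M}$. For a colimit-preserving $\QCoh(X)$-linear functor $\sfF\colon\mathcal C\to\D_G$, define endomorphisms of $\sfF$ by
\[
\partial\colon\sfF\xrightarrow{\ \at\ }\sfL*\sfF=\sfF(f^*\sfL*-)\xrightarrow{\ h\ }\sfF,\qquad\delta=\partial-\sfF(\wt).
\]
They have two properties.
\begin{enumerate}[label=(\alph*)]
\item The operator $\partial$ acts by zero on $\Hom(\cW_\s,\sfF(B)[i])$ for all $B$ and $i$. This follows from Theorem \ref{atiyah}(ii) and naturality of $\at$.
\item We have $\delta_{V*B}=V*\delta_B$, naturally in $B$ and $W$-equivariantly. Indeed, by Theorem \ref{atiyah}(i) the commutator of $\partial$ with $V$ is the action of $h$ on $V$, and the same holds for $\wt$. Taking coinvariants, $\delta$ also commutes with $V_W$.
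\end{enumerate}

\begin{prop}\label{weightzero}
For every Bernstein component $\s$ and every Levi $M$, the torus $\bT$ acts trivially on $f^*\cA_\s$.
\end{prop}
\begin{proof}
Take $\mathcal C=\QCoh(X_M)$ and $\sfF(\cF)=f_*\cF*\cW_\s$. By (a), $\delta$ kills the unit $\cW_\s\to\sfF(\cO)$. Put $N=(\Lie\hat G)^*$. By (b) and naturality, $\delta$ kills each of the maps
\[
(V\otimes(N_W)^{\otimes n})*\cW_\s\longrightarrow\sfF(f^*V).
\]
By Lemma \ref{generation}, it therefore acts by zero on
\[
H^*\RHom(\cW_\s,\sfF(f^*V))=H^*(X_M,f^*V\otimes f^*\cA_\s).
\]
So does $\partial$, and hence so does the $h$-weight of $f^*V$. The bundles $f^*V$ generate $\QCoh(X_M)$, so $f^*\cA_\s$ has $h$-weight zero.

The argument applies to any $h\in\g\cap\Lie\bT$ with centralizer $\hat M$. Finally $Z(\hat G)^W$ acts trivially, because $\cW_\s$ is supported on a single connected component.
\end{proof}

Now take $\mathcal C=\D_M$ and $\sfF=E_{\iota_*\cO}$. This functor is a module over the structure sheaf of the graph of $f$, so it is $\QCoh(X)$-linear. Let $e\colon\Eis_P\to\sfF$ be induced by $\cO\to\iota_*\cO$.

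\begin{lem}\label{scalar}
There is a constant $s\in\Lambda$ with $\delta\circ e=s\cdot e$.
\end{lem}
\begin{proof}
Work on $\mathcal Y^I$ with one leg. The module structure in the proof of Proposition \ref{enhanced} attaches a sheaf $\Delta_N$ to each representation $N$ of ${}^LP$. It pushes forward to $E_N$, and \eqref{strata} holds for it naturally in $N$.

Write $\hat{\mathfrak p}$ and $\hat{\mathfrak m}$ for the intersections of $\Lie\hat P$ and $\Lie\hat M$ with $\g$. The map $\partial\circ e$ is obtained by integrating
\[
\Delta\xrightarrow{\ \xi\ }\Delta_{\g^*}[2](1)\to\Delta_{\hat{\mathfrak p}^*}[2](1)
\]
over $\Div^1$ and evaluating at $h$. The quotient $\hat{\mathfrak p}^*/\hat{\mathfrak m}^*=\hat{\mathfrak u}^*$ has negative $h$-weights. So $\Delta_{\hat{\mathfrak u}^*}$ is supported on strata with $d>0$, and $\RHom(\Delta,\Delta_{\hat{\mathfrak u}^*})=0$.

The displayed map therefore lifts uniquely to $\Delta_{\hat{\mathfrak m}^*}[2](1)$. The lift is determined on the stratum $d=0$, where it is the constant term $\xi^M$ of $\xi$. Hence $\partial\circ e=e\circ\Eis_P(\varphi)$, where $\varphi$ is the integral over $\Div^1$ of the class $h\circ\xi^M\in H^2(\Bun_M\times\Div^1,\Lambda(1))$.

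Thus $\varphi$ is a locally constant function on $\Bun_M$. Applying the constant term to \eqref{localleibniz} shows that $\varphi-\wt$ commutes with $T_{V|_{\hat M}}$ for all $V$. These operators link all connected components of $\Bun_M$, so $\varphi-\wt$ is constant.
\end{proof}

\subsection{Whittaker coefficients of Eisenstein series}

Fix any Bernstein component $\s$ of $G(F)$. Put
\[
\cW_M=i_{1!}r_PW_\s,\qquad c_M=\iHom(\cW_M,-),\qquad\cB=c_M(\cW_M).
\]
Let $u\colon\cW_\s\to\Eis_P\cW_M$ be the unit of Frobenius reciprocity.

\begin{thm}\label{eis}
There is an isomorphism $c_\s(E_\cF B)\simeq\sfp_*(\cF\otimes\sfq^*c_MB)$, natural in $\cF\in\QCoh(X_P)$ and $B\in\D_M$. The map $c_\s(u)$ is adjoint to an algebra map $\sfp^*\cA_\s\to\sfq^*\cB$, which induces the $\cA_\s$-module structure on $c_\s(E_\cF B)$.
\end{thm}
\begin{proof}
By rigidity there is a $\QCoh(X_M)$-linear functor $n\colon\D_M\to\QCoh(X_P)$ with
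\[
R\Gamma(X_P,\cF\otimes n(B))=\RHom(\cW_\s,E_\cF B).
\]
Then $c_\s(E_\cF B)=\sfp_*(\cF\otimes n(B))$. The map $u$ is a section of $n(\cW_M)$. It induces
\[
\beta\colon\sfq^*c_MB\to\sfq^*c_MB\otimes n(\cW_M)=n(c_MB*\cW_M)\to n(B).
\]
We show that $\beta$ is an isomorphism. We may assume that $B$ has a single $h$-weight $k$.

A line subbundle of a trivial vector bundle has degree $\le0$, with equality only if it is constant. Apply this to the line bundle $\det\Lie U^-$ of a $P^-$-reduction of the trivial $G$-bundle. We find that $i_1^*\Eis_P$ vanishes in negative $h$-weight, and equals $I_Pi_1^*$ in $h$-weight zero. Now test against representations of $\hat M$ and use Frobenius reciprocity. It follows that $\sfq_*n(B)$ has $h$-weights $\le k$, and that $\sfq_*\beta$ is an isomorphism in $h$-weight $k$.

By Lemma \ref{nakayama}, the $h$-weight $k$ part of $\iota^*n(B)$ is $c_MB$. The same lemma, applied to the highest weight of the cone of $\beta$, reduces us to showing that $\iota^*n(B)$ has no other $h$-weights. Equivalently, we need
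\begin{equation}\label{need}
\RHom(\cW_\s,\sfF B')=0\quad\text{whenever $B'$ has $h$-weight $k'\neq0$},
\end{equation}
where $\sfF=E_{\iota_*\cO}$.

Since $\hat H/\hat P$ is quasi-affine, $(\Lie\hat P)^*$ embeds in a representation $N$ of ${}^LH$. We may take $N$ to be a sum of external products. The action $N_W*\sfF\to\sfF$ commutes with $\delta$, by (b) for the factor $G$ and by naturality for the factor $M$. By Lemma \ref{scalar}, $\delta-s$ therefore kills all the maps
\[
(N_W)^{\otimes j}*\Eis_P\longrightarrow\sfF.
\]
Apply Lemma \ref{generation} with $\cN=n(B')$. It shows that $\delta$ acts as $s$ on $H^*\RHom(\cW_\s,\sfF B')$. By (a), $\delta$ also acts there as $-k'$. So this group vanishes unless $k'=-s$.

The constant $s$ depends neither on $B'$ nor on $\s$. Take $\s$ to be the Iwahori component and $B'=\cW_M$. Then $k'=0$, and the group is $\End(r_PW_\s)\ne0$. Hence $s=0$, which proves \eqref{need}.

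Finally, regard $E$ as a functor $\QCoh(X_P)\otimes_{\QCoh(X_M)}\D_M\to\D_G$. We have shown that its left adjoint is defined on the objects $\cG*\cW_\s$, with value $\sfp^*\cG\otimes\cW_M$. This adjoint is $\QCoh(X)$-linear by rigidity. Its effect on inner endomorphisms is the required algebra map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eisintro}]
On compact objects $c_\psi=\bigoplus_\s c_\s$. Take $\cF=\cO$ in Theorem \ref{eis}, sum over $\s$, and use $r_PW_\psi\simeq W_{\psi_M}$.
\end{proof}

\section{The Whittaker algebra}

From now on $\s=[M,\sigma]$ is good, with $M$ standard. We drop the subscript $\s$ from $C$, $c$, $\cW$ and $\cA$, and we restrict all spectral stacks to $C$.

\subsection{Supercuspidal components}

Let $P$ be any parabolic with Levi $M$, and put $\tau=r_PW_\s$. This is a finitely generated projective representation, supported on the components of the Weyl conjugates of $\sigma$. Let $\sigma'$ be an irreducible representation in one of these components. The dimension of
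\[
\Hom(\tau,\sigma')=\Hom(W_\s,I_P\sigma')
\]
is invariant under unramified twists of $\sigma'$, and depends only on the semisimplification of $I_P\sigma'$. So it is independent of $\sigma'$ and $P$. It equals one because $\End(W_\s)$ is commutative.

Thus $\tau$ is a projective generator of these components, and its endomorphism ring is their center $\fZ_M$. Line bundles on tori are trivial, so these properties determine $\tau$ up to isomorphism. In particular $\tau$ is independent of $P$, and it is invariant under unramified twists and under $N_G(M)(F)$. As before, $\cW_M=i_{1!}\tau$ and $\cB=\iHom(\cW_M,\cW_M)$.

\begin{lem}\label{cuspidal}
The algebra $\cB$ is a nonzero vector bundle on $X_M$ with semisimple fibers.
\end{lem}
\begin{proof}
The complex $\cB$ is coherent by \cite[Theorem 5.3.5]{HM}. A sheaf with irreducible parameter is a sum of supercuspidal complexes on basic strata \cite[\S X.2]{FS}. A supercuspidal block is the category of modules over an Azumaya algebra on a torus. The map from this torus to the coarse space of $X_M$ is equivariant for unramified twists, so it is finite \'etale.

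Let $V$ be a representation of $\hat M$. After forgetting the Weil action, $T_V$ commutes with unramified twists. So $T_V\cW_M$ is compact and invariant under such twists. Its cohomology modules are therefore locally free over the centers. Hence $T_V\cW_M$ is a sum of shifted projectives.

Suppose $H^n(\cB)\ne0$. Then there are Bernstein summands $\tau_1$ and $\tau_2={}^w\tau_1$ of $\tau$, and some $V$, such that $\tau_2$ is a direct summand of $T_V\tau_1[n]$. Transport this by $w$ and iterate. For every $k\geq1$ we find that ${}^{w^k}\tau_1$ is a summand of some $T_{V_k}\tau_1[kn]$. So $H^{kn}(\cB)\ne0$ for all $k$. Since $\cB$ is bounded, $n=0$.

Consequently $R\Gamma(\End(V)\otimes\cB)=\End(T_V\cW_M)$ is a locally free separable algebra over the coarse space, for every $V$. This shows that $\cB$ is a vector bundle. Let $J$ be the radical of its fiber at $\phi$. Then $(\End(V)\otimes J)^{S_\phi}$ is a nilpotent ideal in a semisimple algebra. It vanishes for all $V$, so $J=0$.
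\end{proof}

\subsection{Local freeness}

\begin{prop}\label{bundle}
The complex $\cA$ is a vector bundle on $C$.
\end{prop}
\begin{proof}
The representation $I_P\tau$ is a projective generator of the block $\s$. So $W_\s$ is a summand of a finite sum of copies of it. By Theorem \ref{eis}, $\cA$ is a summand of a finite sum of copies of $\sfp_*\sfq^*\cB$. In particular it is coherent.

Let $\phi$ be a closed point of $C$, lifted to $X_M$. By Gulliksen's theorem \cite[\S4.1]{AG}, the dual of $H^*(\phi^*\cA)$ is a finitely generated equivariant module over the symmetric algebra on $H^2(W,\Lie\hat G)$. The torus $\bT$ acts trivially on this module by Proposition \ref{weightzero}. It has no invariants in $H^2(W,\Lie\hat G)$, since $X_M$ is smooth at $\phi$. So the generators of the symmetric algebra act by zero, and $H^*(\phi^*\cA)$ is finite-dimensional. Every point specializes to a closed point, so $\cA$ is perfect.

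The torus $\bT$ is maximal in the reductive group $S_\phi$. So $S_\phi$ acts on $H^*(\phi^*\cA)$ through a finite quotient.

Let $(\cG,\cB')$ be $(\cA,\cB)$ or $(\cA^\vee,\cB^\vee)$. In both cases $\cG$ is a summand of a finite sum of copies of $\sfp_*\sfq^*\cB'$, using Grothendieck duality in the second. Let $b$ be the top cohomological degree of $\cG$. Choose a closed point $\phi$ with $H^b(\phi^*\cG)\neq0$. For some $n\ge1$, the $n$-th tensor power of this space has nonzero $S_\phi$-invariants. Global sections on $C$ are exact, so $H^{nb}(C,\cG^{\otimes n})\ne0$.

This group is a summand of a sum of copies of
\[
H^{nb}(X_P,\sfp^*\cG^{\otimes(n-1)}\otimes\sfq^*\cB')=H^{nb}(X_M,f^*\cG^{\otimes(n-1)}\otimes\cB').
\]
The equality holds by Lemma \ref{nakayama}, since the complex on the right has $h$-weight zero. The right side vanishes unless $nb\le(n-1)b$. Hence $b\le0$. Both $\cA$ and $\cA^\vee$ are connective, so $\cA$ is a vector bundle.
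\end{proof}

\subsection{Separability}\label{ss:sep}

Let $P_+$ and $P_-$ be opposite parabolics with Levi $M$. We decorate the associated maps and functors by $\pm$. Fix isomorphisms $r_\pm W_\s\simeq\tau$. By Frobenius reciprocity they give maps $u_\pm\colon W_\s\to I_\pm\tau$. By second adjointness their inverses give maps $v_\mp\colon I_\mp\tau\to W_\s$.

Apply $c$, use the adjunctions for $\sfp_\pm$, and restrict to $X_M$. We obtain maps of vector bundles
\[
\bar u_\pm\colon f^*\cA\to\cB,\qquad\bar v_\pm\colon\cB\to f^*\cA\otimes\iota_\pm^*\omega_{\sfp_\pm}.
\]

\begin{thm}\label{sep}
The maps $\bar u_\pm$ and $\bar v_\pm$ are isomorphisms. For every $P$ with Levi $M$, the algebra map $\sfp^*\cA\to\sfq^*\cB$ is an isomorphism. In particular Theorem \ref{main}(i) holds.
\end{thm}
\begin{proof}
We first work over a small dense open subset of the coarse space of $C$. Let $\fZ=\End(W_\s)$. The cover $\Spec\fZ_M\to\Spec\fZ$ is generically Galois with group $N_G(M)/M$, and the Fargues--Scholze map for $M$ is equivariant for this group. So this cover is pulled back from the one in Lemma \ref{jacobian}. Thus $c(\fZ_M\otimes_\fZ\cW)=f_*f^*\cA$.

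There are unique $\fZ_M$-linear maps
\[
\tilde u_\pm\colon\fZ_M\otimes_\fZ W_\s\to I_\pm\tau,\qquad\tilde v_\pm\colon I_\pm\tau\to\fZ_M\otimes_\fZ W_\s
\]
such that $\tilde u_\pm$ extends $u_\pm$ and $(\mathrm{Tr}\otimes1)\tilde v_\pm=v_\pm$. The functor $c$ carries them to $f_*\bar u_\pm$ and $f_*\bar v_\pm$, when we trivialize the dualizing sheaves by $t_{P_\pm}$.

Generically, parabolic inductions are irreducible and $W_\s$ is a generator of the block. Applying $\Hom(W_\s,-)$ to $\tilde u_\pm$ gives the identity of $\fZ_M$. So $\tilde u_\pm$ is an isomorphism. Hence $f^*\cA$ and $\cB$ have the same rank. The composites $\tilde u_\pm\tilde v_\pm$ are multiplication by rational functions $C_\pm$ on $\Spec\fZ_M$, and
\begin{equation}\label{uv}
\bar u_\pm\bar v_\pm=C_\pm\cdot t_{P_\pm}.
\end{equation}

We claim that $\tilde u_-\tilde v_+$ is the standard intertwining operator $J\colon I_+\tau\to I_-\tau$. The unit $\tau\to r_-I_+\tau$ of second adjointness is the inclusion of the open cell. So, up to the choice of Haar measure, $J$ is the $\fZ_M$-linear map for which
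\[
\tau\to r_-I_+\tau\xrightarrow{\ r_-J\ }r_-I_-\tau\to\tau
\]
is the identity \cite[IV.1]{Wal}. For $\tilde u_-\tilde v_+$, this composite factors through $\fZ_M\otimes_\fZ\tau$. The first map is $\fZ_M$-linear and is a section of $\mathrm{Tr}\otimes1$, so it is given by the diagonal idempotent of $\fZ_M\otimes_\fZ\fZ_M$. The second map is multiplication. Their composite is the identity, which proves the claim.

By symmetry $\tilde u_+\tilde v_-$ is the opposite intertwining operator. So $C_+C_-$ is a constant multiple of $\mu^{-1}$, where $\mu$ is Harish-Chandra's function. The function $\mu$ is a product of rank one factors. Each factor is a rational function of one character of the torus, with finite nonzero values at $0$ and $\infty$ (see \cite[IV.3]{Wal} and Silberger's formula in \cite[\S1]{Hei}). Thus $\mu$ is balanced.

We now return to all of $X_M$, and pull back along a map $\bT\to X_M$ as in \S\ref{ss:jac}. The \'etale cover $\Spec\fZ_M$ splits over $\bT$. So the determinant of $C_+C_-$ on $\cB$ is, up to a constant, a product of functions $z\mapsto\mu(\sigma'\otimes z)^{-1}$. By \eqref{uv} and Lemma \ref{jacobian}(i), the function
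\[
\det(\bar u_+\bar v_+)\det(\bar u_-\bar v_-)
\]
is balanced. It is also regular, so it is a unit. The four maps are maps between vector bundles of equal rank, so all of them are isomorphisms.

The cone of $\sfp^*\cA\to\sfq^*\cB$ is perfect and is killed by $\iota^*$. It vanishes by Lemma \ref{nakayama}. By Lemma \ref{cuspidal}, the trace form of $\cA$ is nondegenerate at all closed points, and hence everywhere.
\end{proof}

The separability idempotent attached to the trace form has two consequences. First, every $\cA$-module $\cN$ is a summand of $\cN\otimes\cA$. Second, $\RHom_\cA$ is a direct summand of $\RHom_\cO$. We also record that Theorems \ref{eis} and \ref{sep} give an isomorphism of $\cA$-modules
\begin{equation}\label{free}
c(E_\cF\cW_M)\simeq\sfp_*\cF\otimes\cA.
\end{equation}

\section{The equivalence}

The category $\D_\s$ is generated by the objects $E_\cF\cW_M$, for all $P$ with Levi $M$ and all perfect $\cF$ on $X_P$. These objects are compact by (F1). In particular $\D_\s$ is stable under the spectral action. It contains $\cW$.

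\subsection{Full faithfulness}

\begin{thm}\label{ff}
For all $A\in\D_G$ and $B\in\D_\s^\omega$, the map $\RHom(A,B)\to\RHom_\cA(cA,cB)$ is an isomorphism.
\end{thm}
\begin{proof}
Regard $c$ as a functor to $\cA$-modules in $\QCoh(C)$. Since $\cW$ is compact, $c$ preserves colimits, and its left adjoint $\cN\mapsto\cN\otimes_\cA\cW$ is fully faithful. Hence $c$ also has a right adjoint $r$, and $r$ is fully faithful. We must show that
\[
K=\mathrm{cone}(B\to rcB)
\]
vanishes. We have $cK=0$, and therefore $\RHom(K,rcB)=0$. So it suffices to prove $\RHom(K,B)=0$, for then the identity of $K$ is zero.

The objects $B$ satisfying the theorem form a thick subcategory stable under Hecke operators. Fix a parabolic $P_-$ with Levi $M$. Strictly $\hat P_-$-antidominant characters $\cL$ of ${}^LM$ are ample on $\hat G/\hat P_-$. So the bundles $V\otimes\cL$, with $V$ a representation of $\hat G$, generate $\QCoh(X_{P_-})$. We may therefore assume
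\[
B=\Eis_{P_-}(\cL*\cW_M).
\]
The operator $\cL*-$ is a central translation on $\Bun_M$. By (F2), there is a point $b$ with $G_b=M$ such that
\[
B=i_{b!}\tau,\qquad B^\sharp:=\Eis_{P_+}(\cL*\cW_M)=i_{b\sharp}\tau.
\]
We make two claims.
\begin{enumerate}
\item We have $i_{b'}^*K=0$ for every proper specialization $b'$ of $b$.
\item We have $\RHom(\tau,i_b^*K)=0$.
\end{enumerate}
By (1), the restriction of $K$ to the closure of $b$ is extended by zero from $b$. So $\RHom(K,B)=\RHom(i_b^*K,\tau)$. By (2), $i_b^*K$ has no summand in the Bernstein components generated by $\tau$. So this complex vanishes, as required.

For (1), let $\pi$ be a compact object on the stratum $b'$. Then $\RHom(i_{b'\sharp}\pi,B)=0$. By (F2) and Theorem \ref{eis}, we have $c(i_{b'\sharp}\pi)=\Eis_Q^\spec\cG$, where $\cG$ has strictly $\hat Q$-dominant weight $\chi$. The norm of $\chi$ is that of the Newton point of $b'$. It is strictly larger than the norm of the Newton point of $b$, which is the norm of the weight of $\cL$. By Lemma \ref{orth}(i), $\RHom_\cO(c\,i_{b'\sharp}\pi,cB)=0$. Its summand
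\[
\RHom_\cA(c\,i_{b'\sharp}\pi,cB)=\RHom(i_{b'\sharp}\pi,rcB)
\]
vanishes too. Hence $\RHom(i_{b'\sharp}\pi,K)=0$.

For (2), we must show that the $\fZ_M$-linear map
\begin{equation}\label{top}
\fZ_M=\RHom(B^\sharp,B)\longrightarrow\RHom_\cA(cB^\sharp,cB)
\end{equation}
is an isomorphism. By \eqref{free} and Lemma \ref{orth}(ii), restriction to the open cell identifies the target with $R\Gamma(X_M,\cB\otimes\omega_{\iota_-})$. The line bundle $\omega_{\iota_-}$ is trivial, so this is a free $\fZ_M$-module of rank one. It suffices to find a map $B^\sharp\to B$ whose image under $c$ is invertible on the open cell.

Let $V$ be the irreducible representation of $\hat G$ with extremal weight $\cL$. There is a $\hat P_+$-map $\cL\to V$ and a $\hat P_-$-map $V\to\cL$ whose composite is the identity. By Proposition \ref{enhanced} they give the outer arrows in
\[
B^\sharp\to V*\Eis_{P_+}\cW_M\xrightarrow{\ v_+\ }V*\cW\xrightarrow{\ u_-\ }V*\Eis_{P_-}\cW_M\to B.
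\]
After applying $c$, the restriction of this composite to the open cell is a map $\cB\to\cB\otimes\omega_{\iota_-}$. Over the generic locus it equals $\bar u_-\bar v_+$, in the canonical trivializations of the dualizing sheaves. By Lemma \ref{jacobian}(ii) it equals $\bar u_-\bar v_+$ everywhere. This is invertible by Theorem \ref{sep}. So \eqref{top} is an isomorphism.
\end{proof}

\subsection{Essential surjectivity and splitting}

\begin{lem}\label{coherent}
For every compact $A\in\D_G$, the complex $cA$ is coherent.
\end{lem}
\begin{proof}
By (F1) and (F3), we may assume $A=\Eis_QA'$. Here $Q$ is standard with Levi $L$, possibly $L=G$, and $A'\in\D_L^{\mathrm{cusp}}$ is compact. By Theorem \ref{eis}, it suffices to show that $\iHom(i_{1!}r_QW_\s,A')$ is coherent.

The non-supercuspidal Bernstein summands of $r_QW_\s$ lie in $\D_L^{\mathrm{Eis}}$. So do their Hecke translates, by Proposition \ref{enhanced}. These summands contribute zero. The supercuspidal summands are summands of $W_{\psi_L}$ with irreducible parameter, and \cite[Theorem 5.3.5]{HM} applies to them.
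\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Theorem \ref{ff} and Lemma \ref{coherent}, $c$ embeds $\D_\s^\omega$ as a thick subcategory of $\Coh(C,\cA)$. By Takaya's theorem \cite[Proposition 3.5.5]{HM}, the complexes $\sfp_*\cF$ generate $\Coh(C)$ as a thick subcategory, where $P$ has Levi $M$ and $\cF$ is perfect. By \eqref{free}, the image of $c$ therefore contains $\cN\otimes\cA$ for every coherent $\cN$. By separability it is all of $\Coh(C,\cA)$.

Let $A\in\D_G$ be compact. By Lemma \ref{coherent}, we have $cA\simeq cB$ for some $B\in\D_\s^\omega$. By Theorem \ref{ff} this isomorphism comes from a map $A\to B$. Its fiber $K$ is compact, and $cK=0$. It remains to show that every such $K$ is orthogonal to $\D_\s^\omega$ on both sides. Theorem \ref{ff} gives $\RHom(K,\D_\s^\omega)=0$.

In particular $\RHom(K,T_V\cW)=0$ for all $V$. The component $\s^\vee$ is good for $\psi^{-1}$. The duality $\Dbz$ carries Hecke operators to Hecke operators \cite[\S4.6]{HM}. So (F4) gives $c_{\s^\vee}(\Dbz K)=0$, and (F1) gives $\Dbz\D_\s^\omega=\D_{\s^\vee}^\omega$. Theorem \ref{ff} for $\s^\vee$ now shows that
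\[
\RHom(B',K)=\RHom(\Dbz K,\Dbz B')=0
\]
for all $B'\in\D_\s^\omega$.
\end{proof}

\subsection{Applications}

\begin{lem}\label{rankone}
Let $C$ be a connected component of $\Par_G$ containing the image of an irreducible parameter for a standard Levi $M$. Suppose that $M$ satisfies \textup{(Cusp)}. Then there is a good component $\s=[M,\sigma]$ over $C$ such that $c_\psi$ induces an equivalence $\D_\s^\omega\simeq\Coh(C)$. The category $\D_\s$ contains the Eisenstein series of all cuspidal sheaves on $\Bun_M$ lying over $C$.
\end{lem}
\begin{proof}
By (Cusp), all cuspidal sheaves on $\Bun_M$ lie over the irreducible locus. Over that locus the spectral action on the Whittaker sheaf is inverse to $c_{\psi_M}$. So over each connected component of that locus, the summand of $W_{\psi_M}$ has inner endomorphism algebra $\cO$, and its Hecke translates generate. In particular this summand lies in a single Bernstein component.

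Choose one such component over $C$, containing $\sigma$, and put $\s=[M,\sigma]$. It is good by (F4). The Weyl conjugates of $\sigma$ meet every component of $X_M$ over $C$. So $\tau=r_PW_\s$ is the whole summand of $W_{\psi_M}$ over $C$, and $\cB=\cO$. By Theorem \ref{sep}, $\cA_\s$ has rank one, so $\cA_\s=\cO_C$. By Theorem \ref{eis}, the functors $c_{\s'}$ for $\s'\ne\s$ vanish on $\D_\s$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Apply Lemma \ref{rankone} to every component of $\Par_G^{\mathrm{red}}$. The resulting categories $\D_\s$ lie over distinct components, so they are orthogonal. By (F1) and (F3), the Eisenstein part is generated by Eisenstein series of cuspidal sheaves on proper Levi subgroups. Hence it is the sum of these categories. The last assertion follows by passing to orthogonal complements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{applications}]
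Tori satisfy (Cusp) by \cite{Zou}, so (i) follows from Lemma \ref{rankone}.

Very well-understood groups and their standard Levi subgroups satisfy (Cusp) by \cite[Theorem 8.0.2]{HM}. The running assumption there is Theorem \ref{eisintro}, and the Hecke stability of the Eisenstein part used there is Proposition \ref{enhanced}. So (iv) follows from Theorem \ref{reduction}. So does (iii), because the proper Levi subgroups of $\mathrm G_2$ are a torus and two copies of $\mathrm{GL}_2$.

For (ii) we use the classification of cuspidal sheaves in \cite[\S1.1]{BMK}. It attaches to each $(\phi,\rho)$ a coherent sheaf $\mathcal V$ supported over $\phi^{\mathrm{ss}}$. These sheaves are pairwise orthogonal, and $\RHom(\mathcal V,\mathcal V)=\Lambda$. They satisfy $\RHom(\Eis_Q^\spec\cG,\mathcal V)=0$ whenever $Q$ is proper and $\cG$ has $\hat Q$-dominant weight.

Let $B$ correspond to $\mathcal V$ under (i). By Theorems \ref{ff} and \ref{eis}, we have $\RHom(\Eis_QA,B)=0$ whenever $Q$ is proper and $A$ is compact of $\hat Q$-dominant weight. By (F2), the non-basic stalks of $B$ vanish and its basic stalks are supercuspidal. Since $\RHom(B,B)=\Lambda$, the sheaf $B$ is a shift of $i_{b!}\pi$, for a basic $b$ and an irreducible supercuspidal $\pi$. The parameter of $\pi$ is $\phi^{\mathrm{ss}}$ by linearity over the spectral Bernstein center. Orthogonality gives the injectivity.
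\end{proof}

\end{document}
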